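\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\G{\mathbb{G}}
\def\ov{\overline}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\title{On the Hasse-Weil conjecture for some simple Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hasse-Weil conjecture for simple unitary Shimura varieties of real rank at most two, and for the Kuga varieties over them, under a standard hypothesis on the division algebra. The dimension, the totally real field and the level are arbitrary. In each degree the $L$-function, completed with Serre's factors at all bad and archimedean places, is meromorphic and satisfies the expected functional equation. We also obtain partial results in higher rank.
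\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper takes up the global question behind the work of Shen \cite{Sh}. That work computes the semisimple local zeta functions of some quaternionic and unitary Shimura varieties at ramified places. Here we study the complete $L$-functions of Kottwitz's simple Shimura varieties \cite{Ko}, and prove their meromorphic continuation and functional equation when the real rank is at most two.

Let $Y$ be a smooth projective variety over a number field $L$. Serre \cite{Se} attached to $H^i(Y)$ a local factor at every place of $L$. We write $L(H^i(Y),s)$ for the product over the finite places and $\Lambda(H^i(Y),s)$ for the product over all places. The Hasse-Weil conjecture asserts that $\Lambda(H^i(Y),s)$ is meromorphic on $\C$ and that
\begin{equation}\label{fe}
\Lambda(H^i(Y),s)=\varepsilon(H^i(Y),s)\,\Lambda(H^i(Y),i+1-s),
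\end{equation}
where $\varepsilon$ is the product of the local constants of Langlands and Deligne \cite{De}. Proving this for Shimura varieties is a main purpose of the comparison of their zeta functions with automorphic $L$-functions.

For simple Shimura varieties the local comparison is due to Kottwitz \cite{Ko} at almost all places. At ramified places, semisimple versions were obtained by Harris--Taylor \cite{HT}, Scholze--Shin \cite{SS}, Shen \cite{Sh} and Chi--Haines \cite{CH}; see also \cite{DHKZ} for local-global compatibility on Shimura varieties of abelian type. The best known global results concern ball quotients, where one meets standard $L$-functions (cf. \cite{LR,Cl1,HT}), and quaternionic varieties of small dimension (cf. \cite{Vi}). In general three difficulties remain. The semisimple factors forget the monodromy operator. The representation $r_\mu$ of the dual group is not the standard one, and the Hodge numbers of the corresponding motives are usually larger than one. Finally, the reflex field mixes different conjugates of the base field, so that one needs base change along extensions which may not be solvable.

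Let $F$ be a totally real field, $K|F$ a CM extension, and $B$ a central division algebra of degree $n$ over $K$ with an involution of the second kind. Let $G$ be the associated unitary similitude group over $\Q$. If $(p_\sigma,q_\sigma)$ are its signatures at the real places of $F$, the Shimura varieties $Sh_C$ are projective of dimension $d=\sum p_\sigma q_\sigma$, and their \emph{real rank} is $\sum\min(p_\sigma,q_\sigma)$. Throughout the paper we make the following assumption, which is used only to quote base change.
\begin{itemize}
\item[(H)] $K$ contains an imaginary quadratic field, and at each finite place of $K$ the algebra $B$ is either split or a division algebra.
\end{itemize}
Let $E$ be the reflex field. In section 2 we define a CM field $E'\supset E$ inside the Galois closure of $K$. It equals $E$ unless $p_\sigma=q_\sigma$ for some $\sigma$. In real rank at most two we thus have $E'=E$ whenever $n\neq2,4$. By a \emph{Kuga variety} we mean a fiber power of the universal abelian scheme over $Sh_C$; the zeroth power is $Sh_C$ itself. The main theorem is the following.

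\begin{theorem}\label{main}
Assume that the real rank is at most two. Let $C\subset G(\A_f)$ be any sufficiently small open compact subgroup, $Y$ a Kuga variety over $Sh_C$, and $L$ a CM field containing $E'$. Then for every $i$ the function $\Lambda(H^i(Y_L),s)$ is independent of the auxiliary primes $\ell$, is meromorphic on $\C$, and satisfies \eqref{fe}.
\end{theorem}

Besides ball quotients, this covers the varieties of signature $(2,n-2)$ and the quotients of a product of two $(n-1)$-dimensional balls, for every $n$ and every $F$. Nothing is assumed about the level or about the local components of the automorphic representations. In higher rank we prove the following.

\begin{theorem}\label{higher}
Let $C$ and $L$ be as above, with no assumption on the real rank.
\begin{enumerate}
\item If the signature is indefinite at no more than two places of $F$, the conclusion of theorem \ref{main} holds for $H^i(Sh_{C,L})$ whenever $|i-d|>d/3$.
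\item If the signature is indefinite at exactly one place, where it is $(3,q)$ with $q\leq5$, then $L(H^i(Y_L),s)$ is meromorphic on $\C$ for every $i$ and every Kuga variety $Y$.
\end{enumerate}
\end{theorem}

These results fall short of the conjecture for all simple Shimura varieties. We do not treat the middle degree in general rank, and in particular not the varieties of \cite{Sh} of large dimension.

The proof combines several deep known theorems, in two steps.
\begin{itemize}
\item We identify the semisimplified cohomology in each degree as a global Galois representation, using only good places. Caraiani's purity theorem \cite{Ca} then gives the true local factors at all places. This use of purity follows Rapoport \cite{Ra}, Blasius \cite{Bl} and Taylor--Yoshida \cite{TY}, and we claim no novelty for it.
\item The potential automorphy theorem of Patrikis--Taylor \cite{PT} need not apply to the cohomology, which is in general irregular. We apply it to the regular factors from which the cohomology is built. Brauer induction then reduces us to Rankin-Selberg, Asai and exterior square $L$-functions. The use of Brauer's theorem is due to Taylor \cite{Ta}, and Virdol \cite{Vi} has used potential modularity for quaternionic varieties.
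\end{itemize}

The article is organized as follows. In section 2 we introduce the varieties and recall Kottwitz's theorem. In section 3 we describe their Galois representations at all places. In section 4 we prove the functional equation for a class of compatible systems. In section 5 we deduce the theorems.

\section{Some simple Shimura varieties}
We follow \cite{Ko}. Let $c$ be the complex conjugation of $K$ and $\ast$ the involution of $B$. For a $\Q$-algebra $R$ we have
\[G(R)=\{x\in B\otimes_\Q R\mid xx^\ast\in R^\times\}.\]
Let $Z$ be the center of $G$. We fix a Shimura datum for $G$ as in loc. cit., and let $\mu$ be the associated cocharacter, with the sign for which $r_\mu$ describes the cohomology. Uniformizers correspond to geometric Frobenius elements, and $\rec$ denotes the local Langlands correspondence. All number fields are taken inside $\C$, and a CM field is totally imaginary.

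Each $\tau\in\Hom(K,\C)$ gives a projection $G_\C\to GL_n$. The image of $\mu$ has $p_\tau$ weights equal to $e+1$ and $n-p_\tau$ weights equal to $e$, where $e\in\{0,-1\}$ depends only on the sign convention. We have $p_\tau+p_{\tau c}=n$, and $\{p_\tau,p_{\tau c}\}$ is the signature at $\tau|_F$. The reflex field $E$ is the fixed field of the stabilizer of the function $\tau\mapsto p_\tau$ in $\Gal(\ov\Q|\Q)$.

Choose a CM type $\Phi$ of $K$ such that $p_\tau\leq n/2$ for $\tau\in\Phi$. Let $E'$ be the compositum of $E$ and the reflex field of $\Phi$. It is a CM field. If no $p_\tau$ equals $n/2$, then $\Phi$ is unique and $E'=E$. The real rank is $\sum_{\tau\in\Phi}p_\tau$. The similitude and the projections give
\[G_\C\simeq\G_m\times\prod_{\tau\in\Phi}GL_n,\qquad \mu=\mu_0+\sum_{\tau\in\Phi}(1^{p_\tau},0^{n-p_\tau}),\]
where $\mu_0$ is a cocharacter of $Z$ defined over $E'$.

Fix a CM field $L\supset E'$. Let $v$ be a finite place of $L$ with $L_v=\Q_p$, where $p$ is unramified in $K$ and $B$ is split above $p$. Choose a place of $\ov\Q$ above $v$. Its decomposition group preserves $\Phi$ and the function $\tau\mapsto p_\tau$. Its orbits on $\Phi$ correspond to a set $S_v$ of places of $K$, and the places above $p$ form the disjoint union of $S_v$ and $S_v^c$. We write $p_w$ for the value of $p_\tau$ on the orbit $w$. Then
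\[G(\Q_p)\simeq\Q_p^\times\times\prod_{w\in S_v}GL_n(K_w).\]
An unramified representation $\pi_p$ has components $\pi_w$, whose Satake parameters we denote by $s_w\in GL_n(\C)$.

Let $\ell$ be a prime and $\iota:\ov\Q_\ell\simeq\C$ an isomorphism. An irreducible algebraic representation $\xi$ of $G_\C$ defines a $\ov\Q_\ell$-local system $\mathcal L_\xi$, pure of some weight $w(\xi)$. By Matsushima's formula,
\[\varinjlim_CH^i(Sh_C\times\ov\Q,\mathcal L_\xi)=\bigoplus_{\pi_f}\pi_f\otimes H^i_\xi(\pi_f),\]
where $\pi_f$ runs over the finite parts of the $\xi$-cohomological automorphic representations $\pi$ of $G$. The Galois representation $H^i_\xi(\pi_f)$ is pure of weight $i+w(\xi)$ at almost all places. Let $\omega_\pi$ be the central character of $\pi$.

\begin{theorem}[Kottwitz]\label{kot}
There is an integer $a(\pi_f)$, independent of $\ell$ and $\iota$, such that for almost all $v$ as above
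\[\sum_i(-1)^i\,\iota\tr(\Frob_v|H^i_\xi(\pi_f))=a(\pi_f)\,p^{d/2}\,\omega_{\pi,p}(\mu_0(p))\prod_{w\in S_v}\tr(\wedge^{p_w}s_w).\]
\end{theorem}
\begin{proof}
This is theorem 1 of \cite{Ko}, with the trace of $r_\mu$ written out. Indeed, $r_\mu$ is the twist of $\bigotimes_{\tau\in\Phi}\wedge^{p_\tau}$ by $\mu_0$. The Galois group fixes a highest weight vector, so it acts by permuting the tensor factors without signs.
\end{proof}

\section{Galois representations at all places}
By a \emph{system} of weight $w$ over a CM field $M$ we mean a strictly pure compatible system of weight $w$ in the sense of \cite{BLGGT} section 5.1, with coefficient field contained in $\C$. A system $V$ has a semisimple member $V_\iota$ for each $\iota:\ov\Q_\ell\simeq\C$. For each finite place $v$ there is a complex Weil-Deligne representation $D_v(V)$, pure of weight $w$, which is the Frobenius semisimplification of the one attached to $V_\iota$ whenever $v\nmid\ell$. Purity means that the Frobenius eigenvalues are Weil numbers and that, for each $j\geq0$, the power $N^j$ of the monodromy operator maps the part of weight $w+j$ isomorphically onto the part of weight $w-j$.

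At the complex place $v$ given by $\tau:M\to\C$ we put $D_v(V)=\bigoplus_hz^{-h}\bar z^{h-w}$. Here $h$ runs over the Hodge-Tate weights at $\tau$, and the cyclotomic character has Hodge-Tate weight $-1$. We set
\[\Lambda(V,s)=\prod_vL(D_v(V),s),\qquad\varepsilon(V,s)=\prod_v\varepsilon(D_v(V),\psi_v,s),\]
where $\psi$ is a nontrivial character of $\A_M/M$ and the measures are self-dual.

Restriction, induction, tensor products, exterior and symmetric powers, and tensor induction take systems to systems. Indeed, they commute with the formation of Weil-Deligne representations and preserve purity. We write $\As_{M'|M}$ for tensor induction from $M'$ to $M$, and we identify algebraic Hecke characters with systems of rank one.

We call a system \emph{admissible} if it is a twist, by an algebraic Hecke character, of a system which is regular, polarizable and totally odd (cf. \cite{BLGGT} sections 2.1 and 5.1). Admissibility is preserved by restriction to a CM extension and by transport along an isomorphism of fields. If $A$ is admissible of rank at most two, so is $\Sym^kA$: its Hodge-Tate weights are distinct, and the symmetric pairing defining the polarization induces one on the symmetric power.

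\begin{proposition}\label{bc}
Let $\pi$ be a cohomological automorphic representation of $G$. There are a factorization $n=bm$ and an admissible system $A$ over $K$, of rank $b$ and weight $n-m$, with the following property. Put
\[\rho=\bigoplus_{j=0}^{m-1}A(-j).\]
Then for almost all $v$ as in section 2 and all $w\in S_v$, the eigenvalues of $\Frob_w$ on $\rho$ are those of $q_w^{(n-1)/2}s_w$, where $q_w$ is the cardinality of the residue field.
\end{proposition}
\begin{proof}
Under (H), quadratic base change followed by the Jacquet-Langlands correspondence gives a discrete automorphic representation $\Pi$ of $GL_n(\A_K)$ with the following properties: $\Pi^c\simeq\Pi^\vee$; the infinitesimal character of $\Pi$ is that of an algebraic representation; and $\Pi_w\simeq\pi_w$ at almost all places $w$ split over $F$. See \cite{Cl2} and \cite{CL} theorem A.5.2, and cf. \cite{HT} theorems VI.1.1 and VI.2.1.

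By \cite{MW} there is a unique unitary cuspidal representation $\Pi_0$ of some $GL_b(\A_K)$, with $n=bm$, such that $\Pi$ is the isobaric sum of the $\Pi_0|\det|^{(m-1)/2-j}$ for $0\leq j<m$. By uniqueness $\Pi_0^c\simeq\Pi_0^\vee$. The representation $\Pi_0|\det|^{-(b-1)(m-1)/2}$ is therefore regular algebraic, cuspidal and polarizable. By \cite{BLGGT} theorem 2.1.1 and section 5.1, together with \cite{Ca} theorems 1.1 and 1.2, it has an admissible system $A$ with
\[D_w(A)=\rec(\Pi_{0,w})\otimes|\cdot|^{(m-n)/2}\]
at all finite places. This system has the required property.
\end{proof}

The cocharacter $\mu_0$, followed by the norm, defines a homomorphism $\mathrm{Res}_{L|\Q}\G_m\to Z$. Let $\chi_\pi$ be the pullback of $\omega_\pi$ along it. Since $\pi$ is cohomological, $\chi_\pi$ is an algebraic Hecke character of $L$. For $\tau\in\Phi$ let $L_\tau=L\cdot\tau(K)$. This is a CM field. Let $\rho^\tau$ be obtained from $\rho$ by transport to $\tau(K)$ and restriction to $L_\tau$. Put $t=\sum_{\tau\in\Phi}\binom{p_\tau}{2}$ and
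\begin{equation}\label{V}
V_\pi=\chi_\pi(t)\otimes\bigotimes_\tau\As_{L_\tau|L}\big(\wedge^{p_\tau}\rho^\tau\big),
\end{equation}
where $\tau$ runs over representatives of the orbits of $\Gal(\ov\Q|L)$ on $\Phi$. The grading of $\rho$ by weights makes $V_\pi$ a direct sum of systems. Let $V_\pi^i$ be the summand of weight $i+w(\xi)$.

\begin{proposition}\label{glob}
Suppose that $\pi_f$ occurs in the cohomology of $\mathcal L_\xi$.
\begin{enumerate}
\item For every $i$, the semisimplification of $H^i_\xi(\pi_f)|_{\Gal(\ov\Q|L)}$ is the sum of $|a(\pi_f)|$ copies of $V^i_{\pi,\iota}$.
\item If $H^i_\xi(\pi_f)\neq0$, then $|i-d|\leq d/b$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The trace of an element on a tensor induction is a product over its cycles on the set of tensor factors. For almost all $v$ with $L_v=\Q_p$, the trace of $\Frob_v$ on $V_\pi$ is therefore
\[\omega_{\pi,p}(\mu_0(p))\,p^{-t}\prod_{w\in S_v}q_w^{p_w(n-1)/2}\tr(\wedge^{p_w}s_w).\]
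The explicit powers of $p$ and $q_w$ multiply to $p^{d/2}$, because
\[\sum_{\tau\in\Phi}\big(p_\tau(n-1)-p_\tau(p_\tau-1)\big)=d.\]
These places have density one. Theorem \ref{kot} and the Chebotarev theorem thus give
\[\sum_i(-1)^i[H^i_\xi(\pi_f)]=a(\pi_f)[V_{\pi,\iota}]\]
in the Grothendieck group. Every irreducible constituent on either side has a single weight. Comparing the parts of weight $i+w(\xi)$ proves (1). In particular $a(\pi_f)\neq0$.

(2) Estimates of this kind go back to \cite{Cl2}. Consider the list of $n$ integers in which each of $m-1,m-3,\dots,1-m$ appears $b$ times. For some constant $w_0$, the weights of $V_\pi$ are the numbers $w_0+\sum_{\tau\in\Phi}x_\tau$, where $x_\tau$ is a sum of $p_\tau$ entries of the list. They are symmetric about $w_0$. The hard Lefschetz theorem for the canonical class is compatible with $G(\A_f)$, so the degrees in which $\pi_f$ occurs are symmetric about $d$. By (1) we get $w_0=d+w(\xi)$.

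Write $p_\tau=ub+u'$ with $0\leq u'<b$. Summing the largest entries gives
\[|x_\tau|\leq bu(m-u)+u'(m-1-2u)=\frac{p_\tau(n-p_\tau)}{b}-\frac{u'(b-u')}{b}.\]
Hence $|i-d|\leq\sum_{\tau\in\Phi}p_\tau(n-p_\tau)/b=d/b$.
\end{proof}

\begin{proposition}\label{loc}
Let $Y$ be a Kuga variety over $Sh_C$, of any real rank. For each $i$ there is a system $W$ of weight $i$ over $L$, which is a finite direct sum of systems $V^j_\pi$, such that $H^i(Y_L)$ and $W$ have the same $L$-factors and $\varepsilon$-factors at all places of $L$. If $Y=Sh_C$, only $\xi=1$ and $j=i$ occur.
\end{proposition}
\begin{proof}
Let $f:Y\to Sh_C$ be the projection. Its Leray spectral sequence degenerates. Each $R^kf_\ast\ov\Q_\ell$ is a sum of local systems $\mathcal L_\xi$ with $w(\xi)=k$, with multiplicities independent of $\ell$ and $\iota$. Proposition \ref{glob} thus gives a system $W$ of the stated form such that, for every $\iota$, the semisimplification of $H=H^i(Y\times\ov\Q,\ov\Q_\ell)$ is $W_\iota$.

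Let $v\nmid\ell$ be a finite place. Each irreducible constituent of $H$ is a direct summand of $W_\iota$, so its Weil-Deligne representation at $v$ is pure of weight $i$. Taking the part of a given Frobenius weight is an exact functor. By the five lemma, an extension of pure Weil-Deligne representations of weight $i$ is again pure of weight $i$. Hence $H$ is pure at $v$. A pure Frobenius semisimple Weil-Deligne representation is determined by its underlying representation of the Weil group (\cite{TY} lemma 1.4). It follows that the Frobenius semisimple Weil-Deligne representation of $H$ at $v$ is $D_v(W)$.

The archimedean places of $L$ are complex, so the factors there depend only on the Hodge numbers. By the Hodge-Tate comparison theorem these are given by the Hodge-Tate weights of $H$, which are those of $W$.
\end{proof}

\section{Functional equations for some compatible systems}
We call a system $V$ \emph{standard} if $\Lambda(V,s)$ and $\Lambda(V^\vee,s)$ are meromorphic on $\C$ and
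\[\Lambda(V,s)=\varepsilon(V,s)\Lambda(V^\vee,1-s).\]
The functions $\Lambda$ and $\varepsilon$ are multiplicative in direct sums and invariant under induction, cf. \cite{De}. So direct sums and inductions of standard systems are standard.

If $M'|M$ is quadratic with nontrivial automorphism $\theta$, and the $A_j$ are systems over $M'$, then
\begin{equation}\label{as}
\As_{M'|M}\Big(\bigoplus_jA_j\Big)=\bigoplus_j\As_{M'|M}(A_j)\oplus\bigoplus_{j<k}\Ind_{M'}^M(A_j\otimes A_k^\theta).
\end{equation}
Similarly,
\begin{equation}\label{wedge}
\wedge^2\Big(\bigoplus_jA_j\Big)=\bigoplus_j\wedge^2A_j\oplus\bigoplus_{j<k}A_j\otimes A_k.
\end{equation}

We say that a system $A$ over $M$ is \emph{cuspidal} if there is a cuspidal automorphic representation $\Pi$ of a general linear group over $M$ with $D_v(A)=\rec(\Pi_v)$ at every place. We will use two known results.

\begin{theorem}\label{aut}
Let $A,A'$ be cuspidal systems over $M$, let $A''$ be a cuspidal system over a quadratic extension $M'$, and let $\chi$ be an algebraic Hecke character of $M$. Then
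\[A\otimes A'\otimes\chi,\qquad\wedge^2A\otimes\chi,\qquad\As_{M'|M}(A'')\otimes\chi\]
are standard.
\end{theorem}
\begin{proof}
In the last case one may absorb $\chi$ into the automorphic representation, by extending it to a Hecke character of $M'$. Shahidi \cite{Sha2} proves the meromorphic continuation and functional equation of the three automorphic $L$-functions. His local factors agree with those of the Langlands parameters at archimedean and unramified places. At the other places the agreement of the $L$- and $\varepsilon$-factors is part of the local Langlands correspondence \cite{HT} in the first case. In the second case it is the main theorem of \cite{She}, which extends \cite{CST}. In the third case it is proved in \cite{He} for the $L$-factors and in \cite{Shk} for the $\varepsilon$-factors.
\end{proof}

\begin{theorem}[Patrikis--Taylor]\label{pt}
Let $L_1|L$ be a finite Galois extension of CM fields, and let finitely many admissible systems over $L_1$ be given. There is a CM field $L_2\supset L_1$, Galois over $L$, with the following property. If $L_1\subset M\subset L_2$ and $\Gal(L_2|M)$ is solvable, then the restriction to $M$ of each given system is a direct sum of cuspidal systems.
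\end{theorem}
\begin{proof}
After twisting, the systems are pure, regular and totally odd polarized. Theorem 2.1 of \cite{PT} decomposes them over $L_1$ into polarized compatible systems, and provides a field $L_2$ over which each summand is attached to a regular algebraic polarizable cuspidal representation. By theorem 1.7 of loc. cit., each summand has a member which is irreducible over $L_2$. Lemma 2.2.2 of \cite{BLGGT} then descends its automorphy to $M$. Compatibility at the finite places follows from \cite{Ca}. At the complex places it follows from the description of the Hodge-Tate weights in \cite{BLGGT} theorem 2.1.1 and Clozel's purity lemma.
\end{proof}

We can now replace cuspidality by admissibility in theorem \ref{aut}. The advantage is that admissibility survives restriction to any CM extension.

\begin{proposition}\label{key}
Let $L$ be a CM field and $\chi$ an algebraic Hecke character of $L$. The following systems are standard:
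\begin{enumerate}
\item $A\otimes A'\otimes\chi$, where $A,A'$ are admissible over $L$;
\item $\wedge^2A\otimes\chi$, where $A$ is admissible over $L$;
\item $\As_{L_1|L}(A)\otimes\chi$, where $L_1|L$ is a quadratic extension of CM fields and $A$ is admissible over $L_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V$ be the system in question. In the first two cases put $L_1=L$. Apply theorem \ref{pt} to $\{A,A'\}$, to $\{A\}$, or to $\{A,A^\theta\}$ respectively, where $\theta$ generates $\Gal(L_1|L)$. By Brauer's theorem for $\Gal(L_2|L)$ we can write
\[1=\sum_kn_k\Ind_{M_k}^L\eta_k,\]
with $n_k\in\mathbb Z$, $\Gal(L_2|M_k)$ solvable, and $\eta_k$ a character of that group. Each $M_k$ is a CM field, since it lies between two CM fields. Put $V_k=V|_{M_k}\otimes\eta_k$. Moving the negative terms to the left turns Brauer's identity into an isomorphism of representations. Tensoring this isomorphism with $V$, we get
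\begin{equation}\label{br}
\Lambda(V,s)=\prod_k\Lambda(V_k,s)^{n_k},\qquad\varepsilon(V,s)=\prod_k\varepsilon(V_k,s)^{n_k},
\end{equation}
and the same identities for the duals. It suffices to show that each $V_k$ is standard.

In cases (1) and (2), the restrictions of $A$ and $A'$ to $M_k$ are sums of cuspidal systems. After expanding the tensor product, or using \eqref{wedge}, theorem \ref{aut} applies to each summand of $V_k$.

In case (3), suppose first that $M_k\supset L_1$. Then $V_k$ is a twist of $A|_{M_k}\otimes A^\theta|_{M_k}$, and we conclude as in case (1). Otherwise $M'=M_kL_1$ is quadratic over $M_k$, and $V_k$ is a twist of $\As_{M'|M_k}(A|_{M'})$. The group $\Gal(L_2|M')$ is solvable, so $A|_{M'}$ is a sum of cuspidal systems. Their conjugates under $\Gal(M'|M_k)$ are also cuspidal. By \eqref{as}, $V_k$ is a sum of twisted tensor inductions of cuspidal systems, and of inductions of twisted tensor products of cuspidal systems. All of these are standard by theorem \ref{aut}.
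\end{proof}

\section{Cohomology and Hasse-Weil zeta functions}
We return to the notation of sections 2 and 3. Let $\Sigma=\{\tau\in\Phi\mid p_\tau>0\}$. It is in bijection with the set of indefinite places, and it is stable under $\Gal(\ov\Q|L)$. Only the orbits in $\Sigma$ contribute to the tensor product in \eqref{V}.

\begin{proposition}\label{std}
All the systems $V^i_\pi$ are standard in each of the following cases:
\begin{enumerate}
\item the real rank is at most two;
\item $|\Sigma|\leq2$ and $b\leq2$.
\end{enumerate}
\end{proposition}
\begin{proof}
It suffices to write $V_\pi$ as a direct sum of standard systems. Each of them has a single weight, so $V^i_\pi$ will be the sum of some of them. Put $\chi=\chi_\pi(t)$.

Suppose first that $\Sigma=\{\tau\}$ and $p_\tau=2$. Then $L_\tau=L$ and $V_\pi=\chi\otimes\wedge^2\rho^\tau$. As $\rho^\tau$ is a sum of admissible systems, we conclude by \eqref{wedge} and proposition \ref{key} (1), (2).

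In all the remaining cases $|\Sigma|\leq2$, and we claim that $\wedge^{p_\tau}\rho^\tau$ is a sum of admissible systems over $L_\tau$ for every $\tau\in\Sigma$. In case (1) this is clear, since $p_\tau=1$. In case (2), the $p_\tau$-th exterior power of $m$ copies of the standard representation of $GL_b$ is a sum of symmetric powers twisted by powers of the determinant. This decomposition can be made compatible with the grading of $\rho$. Hence $\wedge^{p_\tau}\rho$ is a sum of twists of systems $\Sym^kA$, and these are admissible.

If $\Gal(\ov\Q|L)$ acts trivially on $\Sigma$, the claim shows that $V_\pi$ is a sum of systems $A_1\otimes A_2\otimes\chi$ with $A_1,A_2$ admissible over $L$. Here we allow the trivial system as a factor. Proposition \ref{key} (1) applies.

Otherwise $\Sigma$ consists of two elements which are exchanged. For $\tau\in\Sigma$ the extension $L_\tau|L$ is then quadratic, and
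\[V_\pi=\chi\otimes\As_{L_\tau|L}(\wedge^{p_\tau}\rho^\tau).\]
We expand this by \eqref{as}. The terms of the first kind are standard by proposition \ref{key} (3). Those of the second kind are induced from systems over $L_\tau$ which are standard by proposition \ref{key} (1).
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $W$ be the system of proposition \ref{loc}. It gives all the local factors of $H^i(Y_L)$, so these are independent of $\ell$. By proposition \ref{std} (1), $W$ is standard. Poincar\'e duality and the hard Lefschetz theorem give $W^\vee\simeq W(i)$. Thus $\Lambda(W^\vee,1-s)=\Lambda(W,i+1-s)$, and \eqref{fe} follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{higher}]
(1) Suppose that $\pi_f$ contributes to $H^i(Sh_C)$ and that $|i-d|>d/3$. Proposition \ref{glob} (2) gives $b\leq2$. We conclude as above, using proposition \ref{std} (2).

(2) Here $V_\pi=\chi\otimes\wedge^3\rho^\tau$, where $\rho^\tau$ is a sum of admissible systems over $L$ of total rank $n\leq8$. By theorem \ref{pt} and \eqref{br}, applied to each $V_\pi^i$, we may assume that $\rho^\tau$ is a sum of cuspidal systems $A_j$, of ranks $n_j$, provided we allow any algebraic Hecke character $\chi$. Then $V^i_\pi$ is a sum of twists of systems
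\[\wedge^3A_1,\qquad\wedge^2A_1\otimes A_2,\qquad A_1\otimes A_2\otimes A_3,\]
where the ranks of the factors involved add up to at most eight. We discard the terms which are covered by theorem \ref{aut}, using that $\wedge^{k-1}$ of a cuspidal system of rank $k$ is a twist of its dual. The remaining $L$-functions occur in the constant terms of Eisenstein series on split groups of the following types:
\begin{itemize}
\item $\wedge^3A_1$ with $n_1=6,7,8$: type $E_{n_1}$;
\item $\wedge^2A_1\otimes A_2$ with $(n_1,n_2)=(4,k),(5,2),(5,3),(6,2)$: types $D_{k+3},E_6,E_7,E_7$;
\item $A_1\otimes A_2\otimes A_3$ with ranks $(2,2,k)$ or $(2,3,3)$: types $D_{k+2}$ and $E_6$.
\end{itemize}
Taking the group simply connected allows an arbitrary twist. Indeed, the center of the dual Levi subgroup is then $\G_m$, acting with weight one on the representation in question. The partial $L$-functions are meromorphic by \cite{La,Sha1}. The finitely many omitted factors are meromorphic too, and proposition \ref{loc} finishes the proof.
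\end{proof}

\begin{corollary}
In the situation of theorem \ref{main}, the completed Hasse-Weil zeta function
\[Z(Y_L,s)=\prod_i\Lambda(H^i(Y_L),s)^{(-1)^i}\]
is meromorphic on $\C$, and
\[Z(Y_L,s)=\prod_i\varepsilon(H^i(Y_L),s)^{(-1)^i}\cdot Z(Y_L,\dim Y+1-s).\]
\end{corollary}
\begin{proof}
By the hard Lefschetz theorem, $\Lambda(H^i,i+1-s)=\Lambda(H^{2\dim Y-i},\dim Y+1-s)$. Now take the alternating product of the equations \eqref{fe}.
\end{proof}

\begin{corollary}
Let $F=\Q$ and $n\leq7$. Then for every signature and every sufficiently small $C$, the Hasse-Weil zeta function of $Sh_C$ over any CM field containing $K$ is meromorphic on $\C$.
\end{corollary}
\begin{proof}
We have $E'=K$. Either the real rank is at most two, or the signature is $(3,3)$ or $(3,4)$. So theorem \ref{main} or theorem \ref{higher} (2) applies.
\end{proof}

Finally, we note that section 3 places no restriction on the real rank. What is missing in higher rank is the analogue of theorem \ref{aut} for general exterior powers and tensor inductions.

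\end{document}
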